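\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dlog}{dlog}
\title[Klt fourfolds in large characteristic]{Cohen--Macaulayness, flips and vanishing for klt fourfolds in large characteristic}
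\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that four-dimensional klt singularities are Cohen--Macaulay above an absolute bound on the characteristic. In the same range, klt flips exist for fourfolds, and log Fano contractions of fourfolds onto a positive-dimensional base satisfy vanishing for ample Weil divisors. Over uncountable fields we also bound the index of local complements. We do not assume resolution of singularities or any part of the minimal model program in dimension four. The klt condition is taken in its form that is stable under small perturbations, which is the usual one for any pair with a log resolution.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Acknowledgement}
This paper rests on Xintong Jiang's vanishing and complement theorems for threefolds of Fano type \cite{Jia}. Jiang credits several of the boundedness results behind them to Jihao Liu \cite{Liu}.

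\paragraph{\textbf{Disclosure of AI usage}}
The arguments and the text were produced by an AI system.
\medskip

The affine cone over a smooth Fano threefold $V$, polarized by $-K_V$, has a klt vertex. Its local cohomology in degrees two and three is the sum of the groups $H^1(V,-mK_V)$ and $H^2(V,-mK_V)$. Vanishing on $V$ therefore says that the cone is Cohen--Macaulay. Does this remain true for a klt fourfold singularity with no grading? One would like to degenerate it to a cone. The usual construction of such a degeneration needs a resolution and a minimal model program (MMP) in dimension four.

\subsection{Main results}
We work over an algebraically closed field $k$ of characteristic $p$. In a pair $(Y,\Delta)$ the variety is normal, $\Delta$ is an effective rational divisor, and $K_Y+\Delta$ is $\Q$-Cartier. We write $A_{Y,\Delta}$ for the log discrepancy. Call the pair \emph{uniformly klt} if, for every nonzero regular function $h$ on an affine open set $U$, there is $\delta>0$ with
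\[
 A_{Y,\Delta}(E)\ge\delta\ord_E(h)\qquad\text{for all prime divisors $E$ over $U$}.
\]
This says that log canonical thresholds are positive, and it implies klt. A klt pair with a log resolution is uniformly klt, and so is a strongly $F$-regular pair. Divisorial contractions and flips preserve the condition, because they do not decrease discrepancies. In particular it holds at every stage of an MMP that starts from a smooth variety.

Fix an integer $P\ge5$ for which Kawamata--Viehweg vanishing holds on projective threefolds of Fano type in all characteristics $p>P$ \cite[Theorem~1.3]{Jia}.

In characteristic zero, klt singularities are Cohen--Macaulay \cite{Elk}. This fails in every positive characteristic if the dimension may grow \cite{Yas,Tot}. Totaro asked whether it holds in each fixed dimension for large $p$ \cite{Tot}. In dimension three it was proved by Hacon and Witaszek \cite{HW3}, and then for $p>5$ by Arvidsson, Bernasconi and Lacini \cite{ABL}.

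\begin{theorem}[Cohen--Macaulayness]\label{th:cm}
Let $(Y,\Delta)$ be a uniformly klt pair of dimension four in characteristic $p>P$. Then $\cO_Y(D)$ is Cohen--Macaulay for every integral $\Q$-Cartier Weil divisor $D$. In particular $Y$ is Cohen--Macaulay.
\end{theorem}

It follows that $Y$ is pseudo-rational. It also follows that a $\Q$-Cartier prime divisor $S$ with $(Y,S+\Delta)$ plt is normal, since it is Cohen--Macaulay and regular in codimension one. The theorem cannot be deduced from a splitting of Frobenius on $Y$: in every characteristic there are canonical fourfolds that are not even quasi-$F$-split \cite{TY}.

A \emph{log Fano contraction} is a projective morphism of varieties $\pi:Y\to Z$ with $\pi_*\cO_Y=\cO_Z$, together with a uniformly klt pair $(Y,\Delta)$ such that $-(K_Y+\Delta)$ is $\pi$-ample. The identity of $Y$ is allowed.

\begin{theorem}[Finite generation and flips]\label{th:fg}
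Let $\pi:(Y,\Delta)\to Z$ be a log Fano contraction with $\dim Y=4$, $\dim Z>0$ and $p>P$. For all integral Weil divisors $D_1,\dots,D_r$, the $\cO_Z$-algebra
\[
 \bigoplus_{d\in\Z^r}\pi_*\cO_Y(d_1D_1+\dots+d_rD_r)
\]
is finitely generated. In particular, flips exist for uniformly klt fourfold pairs.
\end{theorem}

In characteristic zero this follows from \cite{BCHM}. For $p>5$, Hacon and Witaszek ran the fourfold MMP in two relative settings, over a $\Q$-factorial fourfold and in semistable families, partly assuming resolution \cite[Theorems~1.1 and~1.2]{HW4}. They deduced that $\Q$-factorial klt fourfolds with a log resolution are Witt-rational \cite[Corollary~4.6]{HW4}.

\begin{theorem}[Relative vanishing]\label{th:van}
Let $\pi$ be as in Theorem~\ref{th:fg}. Then $R^i\pi_*\cO_Y=0$ for $i>0$. If $D$ is a $\pi$-ample integral $\Q$-Cartier Weil divisor, then $R^i\pi_*\cO_Y(D)=0$ for $i>0$.
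\end{theorem}

The last theorem is a case of Birkar's relative complement theorem \cite{Bir} in positive characteristic.

\begin{theorem}[Local complements]\label{th:comp}
There are absolute constants $N_0$ and $P_0$ with the following property. Let $k$ be uncountable with $p>P_0$. Let $\pi:(Y,0)\to Z$ be a log Fano contraction with $\dim Y=4$ and $Z$ affine of positive dimension, and let $z\in Z$ be a closed point. There is $B\ge0$ with $N_0(K_Y+B)\sim0$ such that the minimum of $A_{Y,B}(E)$, over the divisors $E$ with centre in $\pi^{-1}(z)$, is zero.
\end{theorem}

We do not prove that every klt fourfold is uniformly klt. We also do not treat the case where $Z$ is a point, the contraction theorem, or termination.

\paragraph{\textbf{Outline of the proofs}}
We construct one divisorial valuation for which the associated graded rings of all the relevant section rings are section rings on a threefold of Fano type. It plays the part of the plt blow-up in \cite{HW3}.

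Section~\ref{s:filt} gives a way to produce valuations of small log discrepancy without a resolution. The log discrepancy of a valuation bounds its loss under certain Wronskian determinants. Conversely, we show that any filtration with such a bound lies below a valuation with the corresponding log discrepancy.

In Section~\ref{s:deg} we maximize the sum of the first $N$ jumping numbers among valuations of log discrepancy one. This is a finite-level version of Li's normalized volume problem \cite{Li}, solved in characteristic zero in \cite{Blu,Xu,XZ}. If a maximizer were not Abhyankar, Taylor expansion at its generic point would give a better filtration, and Section~\ref{s:filt} would turn it into a better valuation. Maximality then makes the graded ring klt in a valuative sense.

At this stage the graded ring need not be Noetherian or normal. It is, however, closed under Wronskians and under the Cartier operator. In Section~\ref{s:graded} this closure takes the place of Shokurov's saturation condition \cite{Sho}. It shows that the ring agrees, outside codimension three, with a section ring on a threefold of Fano type. Jiang's theorem makes the latter Cohen--Macaulay. Section~\ref{s:lift} uses this depth, as in Grothendieck's Lefschetz theory \cite{SGA}, to prove that the two rings are equal, and derives the four theorems.

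\section{Preliminaries}\label{s:prelim}
In this section $K$ is a function field of dimension $n$ over $k$, and $\omega$ is a nonzero rational top form. Valuations are trivial on $k$ and real-valued unless we say otherwise. A divisorial valuation is a positive multiple of some $\ord_E$.

\subsection{Valuations and log discrepancies}
For a separating transcendence basis $g=(g_1,\dots,g_n)$ define $J(g),h_g\in K^*$ by
\[
 dg_1\wedge\dots\wedge dg_n=J(g)\,\omega,\qquad h_g=g_1\cdots g_n/J(g).
\]
For other tuples put $J(g)=0$. For a valuation $w$ set
\[
 A_\omega(w)=\sup_g w(h_g).
\]
This is the additive form of Temkin's K\"ahler seminorm \cite{Tem}. Since $\dlog$ is additive, we may take the $g_i$ in any subring with fraction field $K$. Put $\theta_i=g_i\,\partial/\partial g_i$. The identity $h_g/h_f=\det(\theta_if_j/f_j)$ gives
\begin{equation}\label{eq:upper}
 A_\omega(w)\le w(h_g)+n\delta\quad\text{if }w(\theta_if)\ge w(f)-\delta\text{ for all }i\text{ and }f.
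\end{equation}

We write $\bar f$ for the initial form of $f$ in $\gr_wK$, and $L_w$ for the fraction field of $\gr_wK$. The valuation is \emph{Abhyankar} if $L_w$ has transcendence degree $n$. In that case $L_w$ is a function field. A \emph{logarithmic basis} is a tuple $g$ whose initial forms are a $p$-basis of $L_w$. For such a basis no cancellation of initial forms occurs in an expansion $f=\sum g^\alpha f_\alpha^q$, where $q$ is a power of $p$ and $0\le\alpha_i<q$. Hence the $\theta_i$ do not decrease $w$, and $A_\omega(w)=w(h_g)$. In particular $A_\omega(\ord_E)=1+\ord_E\omega$. The form
\[
 \bar\omega=\bar h_g\,\dlog\bar g_1\wedge\dots\wedge\dlog\bar g_n
\]
on $L_w$ is independent of the logarithmic basis, by the same determinant identity. These notions also make sense for valuations of higher rank.

Suppose $K=K_0(M)$ for a lattice $M$ with monomials $\tau^m$. The elements $f\tau^m$ with $f\in K_0$ are called homogeneous. The \emph{hull} of $w$ is the valuation $\sum f_m\tau^m\mapsto\min w(f_m\tau^m)$, and $w$ is \emph{invariant} if it equals its hull. Let $\omega$ be homogeneous. For invariant $w$, multilinearity of $J$ shows that homogeneous tuples compute $A_\omega(w)$. So passing to the hull does not increase $A_\omega$. The hull of a divisorial valuation $w$ is divisorial or trivial. If it is trivial, then $w$ is centred on the smooth scheme $\Spec K_0[M]$, where $\omega$ is a generator, and $A_\omega(w)>0$.

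\begin{lemma}\label{lem:perturb}
Let $\nu$ be an Abhyankar valuation of any rank with value group $\Gamma$, and let $F\subset K^*$ be finite. There is a finite set of positive elements of $\Gamma$ with the following property. For every homomorphism $\psi:\Gamma\to\R$ that is positive on this set, there are a real Abhyankar valuation $w$ and an isomorphism $L_\nu\simeq L_w$ such that $w=\psi\circ\nu$ on $F$ and the initial forms of the elements of $F$ correspond. If $\psi$ is nonzero and rational, then $w$ is divisorial. If $\nu$ is invariant and $F$ is homogeneous, then $w$ can be taken invariant.
\end{lemma}
\begin{proof}
By \cite[Theorem~1.1]{KK}, $\nu$ dominates a regular local ring of a model in which any finitely many given functions are units times Laurent monomials in a regular system of parameters. By enlarging $F$ we arrange that this ring has the residue field of $\nu$ and that the values of the parameters form a basis of $\Gamma$. Let $w$ be the monomial valuation with the weights given by $\psi$. In the invariant case do this on $K_0$ and put $w(\tau^m)=\psi\nu(\tau^m)$.
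\end{proof}

When $F$ contains a logarithmic basis $g$ and $h_g$, the tuple $g$ is a logarithmic basis for $w$. Then $\bar\omega$ is unchanged and $A_\omega(w)=\psi\nu(h_g)$.

We also use Izumi's theorem \cite{Rees}: a divisorial valuation centred at a closed point $\fm$ of a normal variety is bounded by a multiple of $\ord_\fm$.

\subsection{Taylor expansions and Wronskians}
A separating basis $g$ determines Hasse derivatives $\partial^{[\alpha]}$. Put $D_\alpha=g^\alpha\partial^{[\alpha]}$. Then $\varphi(f)=\sum D_\alpha(f)y^\alpha$ is the homomorphism $K\to K[[y_1,\dots,y_n]]$ with $\varphi(g_i)=g_i(1+y_i)$ and constant term the identity.

\begin{lemma}\label{lem:taylor}
If $A_\omega(w)\le w(h_g)+\eta$, then $w(D_\alpha f)\ge w(f)-np\eta|\alpha|$ for all $f$ and $\alpha$.
\end{lemma}
\begin{proof}
Replacing $g_i$ by $f$ multiplies $h_g$ by $f/\theta_if$. Hence $w(\theta_if)\ge w(f)-\eta$. The projection onto the term of index $\beta$ in $f=\sum g^\beta f_\beta^p$ is $\prod_i(1-(\theta_i-\beta_i)^{p-1})$, so it decreases $w$ by at most $n(p-1)\eta$. By iteration, every term of $f=\sum g^\beta f_\beta^q$ has value at least $w(f)-n(q-1)\eta$. For $\alpha\ne0$ let $q$ be the least power of $p$ exceeding all $\alpha_i$. Then $q\le p|\alpha|$, and $D_\alpha$ multiplies each term by an integer.
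\end{proof}

For $\delta>np\eta$ put $w_\delta(\sum c_\alpha y^\alpha)=\inf(w(c_\alpha)+\delta|\alpha|)$. This is a valuation on the series for which these numbers tend to infinity. By the lemma $\varphi(f)$ is such a series, and
\begin{equation}\label{eq:disc}
 w_\delta(\varphi(f)-f)\ge w(f)+\delta-np\eta,\qquad w_\delta(\varphi(f))=w(f).
\end{equation}
If $x$ is a separating basis with all $w(x_i)\ge0$, the lemma with $\eta=A_{dx}(w)$ gives
\begin{equation}\label{eq:hasse}
 w(\partial_x^{[\alpha]}f)\ge w(f)-(np+1)A_{dx}(w)|\alpha|.
\end{equation}
Some Hasse derivative of a nonzero polynomial $F\in k[x]$ of order $\deg F$ is a nonzero constant. Therefore $w(F)\le(np+1)A_{dx}(w)\deg F$.

\begin{lemma}\label{lem:dense}
Let $w$ be a nontrivial valuation with $A_\omega(w)<\infty$, let $F\subset K^*$ be finite, and let $\epsilon>0$. There is a divisorial valuation $w'$ with $|w'-w|<\epsilon$ on $F$ and $A_\omega(w')<A_\omega(w)+\epsilon$.
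\end{lemma}
\begin{proof}
Take small $\delta$, then $\eta<\delta/np$ and $g$ as in Lemma~\ref{lem:taylor}. Add $h_g$ to $F$. Write $K=k(g)(\zeta)$ with an irreducible separable equation $Q(g,\zeta)=0$. Put $g'=\varphi(g)$ and let $\zeta_j\in K[y]$ be the truncation of $\varphi(\zeta)$ in degree $j$. As $j$ grows, $w_\delta(Q(g',\zeta_j))$ tends to infinity. For a polynomial $H$ with $H(g,\zeta)\ne0$, the value $w_\delta(H(g',\zeta_j))$ is eventually $w(H(g,\zeta))$. Fix a large $j$.

Divisorial valuations are dense for pointwise convergence \cite[Theorem~2.14]{BJ}. Choose one that is close to $w$ on the coefficients of the finitely many polynomials involved. Let $\mu$ be its monomial extension to $K(y)$ with $\mu(y_i)=\delta$. Newton's method gives a root $\zeta'$ of $Q(g',\cdot)$ in the completion, very close to $\zeta_j$. Restrict $\mu$ along the embedding $g\mapsto g'$, $\zeta\mapsto\zeta'$ of $K$. The resulting valuation $w'$ is close to $w$ on $F$. It is Abhyankar, because its restriction to $k(g')\subset K(y)$ is. The derivation $(1+y_i)\partial/\partial y_i$ of the completion decreases $\mu$ by at most $\delta$ and restricts to $\theta_i$. By \eqref{eq:upper}, $A_\omega(w')\le w'(h_g)+n\delta$. Lemma~\ref{lem:perturb} makes $w'$ divisorial.
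\end{proof}

For a power $q$ of $p$ put $c_q=q^n(q-1)/2$. For a tuple $f$ of $q^n$ elements of $K$ define
\[
 W_q(f)=\det(\partial^{[\alpha]}f_j)\,J(g)^{c_q}=\det(D_\alpha f_j)\,h_g^{-c_q},\qquad 0\le\alpha_i<q.
\]
This Wronskian expresses the determinant of the Frobenius pushforward of the structure sheaf in terms of the canonical class. Let $C$ be the Cartier operator on top forms, and define $\Phi:K\to K$ by $C(f\omega)=\Phi(f)\omega$.

\begin{lemma}\label{lem:wronski}
The multilinear map $W_q$ is independent of $g$ and has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $W_q(ef)=e^{q^n}W_q(f)$ for $e\in K$, and $W_q((g^\alpha)_\alpha)=J(g)^{c_q}$.
\item If the $f_j$ are regular on a smooth model, so is the form $W_q(f)\omega^{c_q}$.
\item $w(W_q(f))\ge\sum w(f_j)-c_qA_\omega(w)$.
\item Let $w$ be Abhyankar, and define $W_q$ and $\Phi$ on $L_w$ using $\bar\omega$. Then $W_q(\bar f)$ is zero or the initial form of $W_q(f)$. The same holds for $\Phi$.
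\end{enumerate}
\end{lemma}
\begin{proof}
The algebra $K\otimes_{K^q}K$ is a truncated polynomial ring over $K$ in the elements $g_i\otimes1-1\otimes g_i$. The coordinates of $f\otimes1$ are the $\partial^{[\alpha]}f$. A change of $g$ acts on the associated graded algebra through its Jacobian matrix. The determinant of this action is a character of $\mathrm{GL}_n$, and scalar matrices show that it is $\det^{c_q}$. This proves independence. Multiplication by $e\otimes1$ has determinant $e^{q^n}$, and the matrix $(\partial^{[\alpha]}g^\beta)$ is unipotent, giving (i). For (ii) use \'etale coordinates. For (iii) let $\eta\to0$ in Lemma~\ref{lem:taylor}. For (iv) use a logarithmic basis. The operators $D_\alpha$ act diagonally on the expansion $\sum g^\beta f_\beta^q$, and $C$ extracts the term with $\beta=0$ from the coefficient of $\dlog g_1\wedge\dots\wedge\dlog g_n$.
\end{proof}

\subsection{Threefolds of Fano type}\label{pre:three}
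For threefolds with $p>5$ we use projective log resolutions \cite{CP}, semiample perturbation \cite[Theorem~1]{Tan}, and the MMP and base point free theorem for klt pairs with big boundary \cite{BW}. Let $S$ be a projective $\Q$-factorial threefold of Fano type.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item The $\Q$-effective divisor classes on $S$ are the rational points of a finite union of rational polyhedral cones. For each cone there is a birational contraction $S\dashrightarrow S_i$ to a $\Q$-factorial threefold, such that for $D$ in the cone, the transform $D_{S_i}$ is semiample and the pullback of $D$ to a common resolution exceeds that of $D_{S_i}$ by an effective exceptional divisor. See \cite{BW} and \cite[proof of Lemma~4.11]{Jia}.
\item Let $A$ be a rational divisor such that $(S,\{-A\})$ is klt, and let $\rho:W\to S$ be a log resolution. Then $R\rho_*\cO(K_W+\ceil{\rho^*A})=\cO(K_S+\ceil A)$, by \cite[Theorem~3]{BK} in the form of \cite[Lemma~8.1]{Jia}. Divisorial sheaves on $S$ are Cohen--Macaulay \cite{ABL}. So duality gives $R\rho_*\cO(\floor{\rho^*A})=\cO(\floor A)$ when $(S,\{A\})$ is klt.
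\item Let $p>P$. If $(S,B)$ is klt, $D$ is integral and $D-(K_S+B)$ is nef and big, then $H^i(S,\cO(D))=0$ for $i>0$ \cite[Theorem~1.3]{Jia}.
\item There are $N_0$ and $P_0\ge P$ such that the following holds for $p>P_0$. If $(S,B)$ is lc with coefficients of the form $1-1/e$ and $-(K_S+B)$ is nef, there is $B^+\ge B$ with $(S,B^+)$ lc and $N_0(K_S+B^+)\sim0$ \cite[Theorem~1.1]{Jia}.
\end{enumerate}
Finally, an $F$-finite klt surface singularity in characteristic $p>5$ is strongly $F$-regular, whatever its residue field \cite[Theorem~1.2]{ST}.

\section{Valuations from filtrations}\label{s:filt}
From now on $k$ is countable. We reduce to this case in Section~\ref{s:lift}.

\subsection{Differentiating the asymptotic order}
Let $B\subset K$ be a $k$-subalgebra with fraction field $K$. A \emph{filtration} is a function $\chi:B\to[0,\infty]$, invariant under $k^*$, with $\chi(0)=\infty$ and
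\[
 \chi(ff')\ge\chi(f)+\chi(f'),\qquad \chi(f+f')\ge\min\{\chi(f),\chi(f')\}.
\]
It is \emph{bounded} if $\chi\le w_0$ for some valuation $w_0$ of $K$. Let $\mathcal B\subset K^*\otimes\Q$ be the cone generated by $B\setminus0$, written multiplicatively. The function $\bar\chi(f)=\lim\chi(f^m)/m$ extends to a homogeneous superadditive function on $\mathcal B$.

Fix $b\in K^*$ and an integer $l>0$, and put $A(w)=A_\omega(w)-w(b)/l$. We only use the infinitely many $q$ with $l\mid c_q$. Assume that
\[
 \widehat W_q=b^{c_q/l}\,W_q
\]
maps tuples in $B$ to $B$.

\begin{proposition}\label{pr:exposed}
Let $\chi$ be a bounded filtration. There is a valuation $w\ge\chi$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\chi(\widehat W_q(f))\ge\sum\chi(f_j)-ac_q$ for all $q$ and $f$, then $A(w)\le a$.
\item If $b=1$ and $\chi(W_q(f))\ge q^n\min\chi(f_j)$ for all $q$ and $f$, then $w(J(g))\ge0$ whenever all $w(g_i)\ge0$.
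\item If $\chi(cf)=\chi(f)+1$ for all $f$, then $w(c)=1$.
\end{enumerate}
Given $h\in B\setminus0$, a function $d:B\setminus0\to\R_{\ge0}$ and $\eta>0$, we can also arrange that
\begin{equation}\label{eq:peak}
 w(h)\le\bar\chi(Fh)+\eta
\end{equation}
for some $F=\prod h_j^{\mu_j}\in\mathcal B$ with $h_j\in B\setminus0$, $\mu_j\ge0$ and $\sum\mu_jd(h_j)\le\eta$.
\end{proposition}
\begin{proof}
\emph{The valuation.} Enumerate $B\setminus0$ as $h_1=h,h_2,\dots$. For a nonnegative real sequence $\lambda$ with $\sum\lambda_jw_0(h_j)<\infty$ and for $e\in\mathcal B$, put
\[
 \phi(\lambda,e)=\sup_\mu\bar\chi(h^\mu e),\qquad\phi(\lambda)=\phi(\lambda,1).
\]
Here $\mu$ runs over the finitely supported rational sequences with $0\le\mu\le\lambda$, and $h^\mu=\prod h_j^{\mu_j}$. This index set is directed and $\bar\chi$ is monotone. The function $\phi(\lambda)$ is finite, nonnegative, measurable, homogeneous and concave. Moreover $\phi(\lambda,h^\nu)=\phi(\lambda+\nu)$.

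Choose $\lambda_1$ in a short interval just below $1$, and $\lambda_j\in(0,\epsilon_j)$ for $j>1$, where $\sum_{j>1}\epsilon_j(d(h_j)+w_0(h_j))\le\eta$. By Fubini's theorem we can make the choice so that all partial derivatives of $\phi$ exist at $\lambda$. By concavity $\phi$ is then differentiable in any finite set of the variables. Hence
\[
 w(e)=\lim_{m\to\infty}\bigl(\phi(m\lambda,e)-m\phi(\lambda)\bigr)
\]
is finite and additive on $\mathcal B$. Superadditivity gives $w\ge\bar\chi\ge\chi$, and (iii) is clear. Expanding high powers of $f+f'$ gives $\bar\chi(e(f+f'))\ge\min\{\bar\chi(ef),\bar\chi(ef')\}$. This inequality passes to $w$, so $w$ is a valuation. Concavity and $\phi\ge0$ give $\lambda_1w(h)\le\phi(\lambda)$. This proves \eqref{eq:peak} when $\lambda_1$ is close enough to $1$.

\emph{The Jacobian estimates.} Let $g$ be a separating basis and write $g_i=g_i'/s$ with $g_i',s\in B$. Fix $e=h^\mu$. For $\varepsilon\in\{0,1\}^n$ put $e_\varepsilon=es^ng^\varepsilon\in\mathcal B$. For $0\le\alpha_i<q$ put
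\[
 f_\alpha=h^{\floor{(q-1)\mu}}s^{n(q-1)}g^\alpha\in B.
\]
Write $\alpha/(q-1)=\sum\pi_\varepsilon(\alpha)\varepsilon$, where $\pi(\alpha)$ is the product probability measure on $\{0,1\}^n$ with this mean. For a fixed divisible $m$, the element $f_\alpha$ is a multiple in $B$ of $\prod_\varepsilon(e_\varepsilon^m)^{\floor{(q-1)\pi_\varepsilon(\alpha)/m}}$. Therefore, uniformly in $\alpha$,
\[
 \chi(f_\alpha)\ge(q-1)\sum_\varepsilon\pi_\varepsilon(\alpha)\bar\chi(e_\varepsilon)-o(q).
\]
The average of $\pi_\varepsilon(\alpha)$ over $\alpha$ is $2^{-n}$. By Lemma~\ref{lem:wronski}(i), the element $e'=s^{2n}J(g)b^{1/l}$ lies in $\mathcal B$, and $\chi(\widehat W_q(f))\le c_q\bar\chi(e^2e')$. Divide by $c_q$ and let $q\to\infty$. In cases (i) and (ii) we obtain, respectively,
\[
 \bar\chi(e^2e')\ge2^{1-n}\sum_\varepsilon\bar\chi(e_\varepsilon)-a,\qquad
 \bar\chi(e^2e')\ge2\min_\varepsilon\bar\chi(e_\varepsilon).
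\]
Take the supremum over $\mu\le m\lambda$, subtract $2m\phi(\lambda)$ and let $m\to\infty$. The first inequality becomes $w(J(g))+w(b)/l\ge\sum w(g_i)-a$, which is (i). The second becomes $w(J(g))\ge2\min_\varepsilon w(g^\varepsilon)$, which gives (ii).
\end{proof}

\subsection{Valuation rings closed under Jacobians}
\begin{lemma}\label{lem:discrete}
Suppose $A_\omega(w)>0$, and $w(J(g))\ge0$ whenever all $w(g_i)\ge0$. Then $w$ is a multiple of some $\ord_E$ with $A_\omega(\ord_E)=1$.
\end{lemma}
\begin{proof}
Let $w(e)>0$. Multiplying the $g_i$ by powers of $e^p$ does not change $h_g$. So we may assume $0\le w(g_i)<pw(e)$, and then $w(h_g)\le npw(e)$. Thus $w(e)\ge A_\omega(w)/np$, and $w$ is discrete. Normalize its value group to be $\Z$. The supremum defining $A_\omega(w)$ is now attained at some $g$. By the proof of Lemma~\ref{lem:taylor} with $\eta=0$, no cancellation occurs in $\sum g^\beta f_\beta^p$. Hence the $\bar g_i$ are $p$-independent in $L_w$. So $w$ is Abhyankar, and therefore divisorial. A logarithmic basis made of a uniformizer and units gives $A_\omega(w)=1-w(J(g))\le1$.
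\end{proof}

\section{A klt degeneration}\label{s:deg}
The results of this section hold in every dimension $n\ge2$ and every positive characteristic. Let $R\subset K_0[t]$ be a normal finitely generated graded $k$-algebra with fraction field $K=K_0(t)$. Let $\fm$ be a homogeneous maximal ideal. Let $\omega$ and $b$ be homogeneous with $\divi(b)\ge l\divi(\omega)$ on $\Spec R$. Then $\widehat W_q$ preserves $R$, by Lemma~\ref{lem:wronski}(ii) and normality. With $A(w)=A_\omega(w)-w(b)/l$, assume:
\begin{itemize}
\item[(U)] For each nonzero homogeneous $h\in R$ there is $C>0$ such that $w(h)\le CA(w)$ for all divisorial valuations $w$ centred at $\fm$.
\end{itemize}
For an Abhyankar valuation $v$ and a valuation $u$ of $L_v$, put $\bar A(u)=A_{\bar\omega}(u)-u(\bar b)/l$.

\begin{theorem}\label{th:deg}
After replacing $k$ by a countable algebraically closed extension, there are an invariant $\Z$-valued divisorial valuation $v$ centred at $\fm$ and homogeneous $f_1,\dots,f_s\in R$ such that $\bar A(u)>0$ for every divisorial valuation $u$ of $L_v$ with all $u(\bar f_i)\ge0$.
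\end{theorem}

\subsection{Existence of a maximizer}
A divisor over an extension of $k$ can be spread out and specialized to $k$, keeping its centre $\fm$ and the orders of $h$, $b$ and $\omega$. So (U) holds with the same constants over every algebraically closed extension. By Lemma~\ref{lem:dense} it then holds for all valuations centred at $\fm$.

A \emph{candidate} is an invariant valuation centred at $\fm$ with finite $A$, defined over some countable algebraically closed extension of $k$. Fix a separable Noether normalization $k[x]\subset R$ with $x_i\in\fm$. We have $J(x)^lb\in R$ and $A_{dx}(w)=A(w)+w(J(x)^lb)/l$. Apply (U) to a homogeneous component of $J(x)^lb$. By \eqref{eq:hasse} there is $C$ such that
\begin{equation}\label{eq:degree}
 w(F)\le CA(w)\deg F
\end{equation}
for all candidates $w$ and all nonzero polynomials $F$ in $x$.

For a filtration $\chi$ of $R$ that is positive on $\fm$, let $a_1(\chi)\le a_2(\chi)\le\cdots$ be its jumping numbers, counted with multiplicity. Thus $a_i$ is the supremum of the $\lambda$ for which $\{\chi\ge\lambda\}$ has codimension less than $i$. Suppose $R$ is spanned by an ideal $I$ and elements $e_i$, where $\chi(e_i)\ge\lambda_i$ and the $\lambda_i$ increase. Then
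\begin{equation}\label{eq:span}
 a_i(\chi)\ge\min\{\lambda_i,\chi(I)\}.
\end{equation}
Put $\Sigma(\chi)=a_1(\chi)+\dots+a_N(\chi)$. Counting polynomials in \eqref{eq:degree} gives $\Sigma(w)\le C_1N^{1+1/n}A(w)$ for all candidates, with $C_1$ independent of $N$. Fix $N$ so large that
\begin{equation}\label{eq:N}
 G_N:=\sum_{i=1}^N\floor{(i-1)^{1/(n-1)}}>2nC_1N^{1+1/n}.
\end{equation}

\begin{lemma}\label{lem:max}
Some candidate maximizes $\Sigma/A$.
\end{lemma}
\begin{proof}
We take a generic limit, as in \cite{Blu}. Let $w_i$ be a maximizing sequence over fields $k_i$, with $A(w_i)=1$. The powers of an element of $\fm$ show that $a_N(w_i)\le Nw_i(\fm)$. So $w_i(\fm)$ is bounded below, and one $j$ satisfies $w_i(\fm^j)>a_N(w_i)$ for all $i$. Fix a linear complement $V$ to $\fm^j$ in $R$. Choose a basis of $V\otimes k_i$ whose $e$th element has value at least $\min\{a_e(w_i),a_N(w_i)\}$.

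Let $k^*$ be a nonprincipal ultraproduct of the $k_i$. A nonzero element of $R\otimes k^*$ is represented by a sequence $f_i$ in the extensions of a fixed finite-dimensional subspace. The norm of $f_i$ is a multiple of $f_i$ and a polynomial in $x$ of bounded degree. By \eqref{eq:degree}, $\lim w_i(f_i)$ is finite. This defines an invariant valuation $v$ centred at $\fm$. Restrict it to a countable algebraically closed subfield over which the limit of the chosen bases is defined. Each inequality $w_i(h_g)-w_i(b)/l\le1$ passes to the limit, so $A(v)\le1$. By \eqref{eq:span}, $\Sigma(v)\ge\lim\Sigma(w_i)$.
\end{proof}

\subsection{Maximizers are Abhyankar}
An \emph{adapted system} for a candidate $v$ consists of homogeneous elements $f_1,\dots,f_s$ with linearly independent initial forms and a homogeneous ideal $I$, such that $R=\sum kf_i+I$, $s\ge N$, and $v(I)$ exceeds the $N$th smallest $v(f_i)$. One exists with $I=\{v>a_N(v)\}$. For any adapted system, $\Sigma(v)$ is the sum of the $N$ smallest $v(f_i)$. A set $T$ of $N$ indices is \emph{extremal} if $\sum_{i\in T}v(f_i)=\Sigma(v)$.

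\begin{proposition}\label{pr:abh}
Let $v$ be a maximizer with an adapted system. For some extremal $T$, the algebra $k[\bar f_i:i\in T]$ has dimension $n$. In particular $v$ is Abhyankar.
\end{proposition}
\begin{proof}
Normalize $A(v)=1$ and suppose that all these algebras have dimension at most $n-1$. Extend $v$ to an algebraic closure $\bar K$ of $K$, with valuation ring $O$ and residue field $k'$. Take $\delta>0$ small, and choose $g$ in Lemma~\ref{lem:taylor} with $np\eta\le\delta/2$. Extend $\varphi$ linearly to $R\otimes_k\bar K\to\bar K[[y]]$. This is expansion at a smooth point, so it is injective. Put $\tilde v=v_\delta\circ\varphi$. By \eqref{eq:disc},
\begin{equation}\label{eq:diag}
 \tilde v(f\otimes c)=v(f)+v(c),\qquad\tilde v(f\otimes1-1\otimes f)\ge v(f)+\delta/2.
\end{equation}

\emph{A gain in determinants.} For a finite tuple $e$ in $R\otimes\bar K$ put
\[
 \|e\|=\min_{\alpha_1,\alpha_2,\dots}\Bigl(v\bigl(\det(\varphi(e_i)_{\alpha_j})\bigr)+\delta\sum_j|\alpha_j|\Bigr),
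\]
where the subscript $\alpha_j$ selects a coefficient. Clearly $\|e\|\ge\sum\tilde v(e_i)$. We claim that for small $\delta$, every set $T$ of $N$ indices satisfies
\begin{equation}\label{eq:gain}
 \|(f_i)_{i\in T}\|\ge\Sigma(v)+\delta G_N/2.
\end{equation}
This is clear if $T$ is not extremal. Otherwise put $B=k[\bar f_i:i\in T]$ and $F=\gr_vK$. The kernel $\mathfrak d$ of $B\otimes_kF\to F$ is generated by the $\bar f_i\otimes1-1\otimes\bar f_i$. Graded $F$-modules are free. Since $B$ is generically smooth of dimension at most $n-1$, the quotient by $\mathfrak d^j$ has rank at most $j^{n-1}$. So the $F$-span of the $\bar f_i\otimes1$ has a homogeneous basis $\bar e_1,\dots,\bar e_N$ with
\[
 \bar e_i\in\mathfrak d^{j_i},\qquad j_i=\floor{(i-1)^{1/(n-1)}}.
\]
Let $\gamma_i$ be the degree of $\bar e_i$, and lift the coefficients to get $e_i=\sum_{m\in T}f_m\otimes c_{im}$. Then $v(\det c)=\sum\gamma_i-\Sigma(v)$. Now lift an expression of $\bar e_i$ as a member of $\mathfrak d^{j_i}$. This writes $e_i$ as a sum of products of degree $\gamma_i$, each with $j_i$ factors $f_m\otimes1-1\otimes f_m$, and of pure tensors of value greater than $\gamma_i$. The expression is independent of $\delta$ and $g$. By \eqref{eq:diag}, $\tilde v(e_i)\ge\gamma_i+j_i\delta/2$ for small $\delta$. Since $\|e\|=v(\det c)+\|(f_i)_{i\in T}\|$, the claim follows.

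\emph{Reduction to the residue field.} For $f\in R\otimes k'$ let $\chi(f)$ be the supremum of $\tilde v$ over the lifts of $f$ to $R\otimes O$. This is a filtration, and $\chi\ge v$ on $R$.

Perform Gaussian elimination on the rows $\varphi(f_1),\dots,\varphi(f_s)$. At each step choose as pivot an entry of the remaining rows for which $v+\delta|\alpha|$ is least, and clear its column in the other remaining rows. The multipliers lie in $O$. We obtain an $O$-basis $e'_1,\dots,e'_s$ of $\sum Of_i$. Any subfamily has a triangular minor on its pivot columns, so its determinant value $\|\cdot\|$ is the sum of its values $\tilde v(e_i')$. Let $\lambda_1\le\dots\le\lambda_s$ be these values. The Cauchy--Binet formula and \eqref{eq:gain} give
\[
 \sum_{i\le N}\lambda_i\ge\Sigma(v)+\delta G_N/2,\qquad
 \sum_{i\le j}\lambda_i\ge\sum_{i\le j}a_i(v)\quad(j\le N).
\]
If $\lambda_N>v(I)$, the second inequality gives $\sum_{i\le N}\min\{\lambda_i,v(I)\}\ge\Sigma(v)+v(I)-a_N(v)$. In either case \eqref{eq:span} shows that, for small $\delta$,
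\begin{equation}\label{eq:better}
 \Sigma(\chi)\ge\Sigma(v)+\delta G_N/2.
\end{equation}

For a tuple $e$ in $R\otimes O$ we have
\[
 \varphi(\widehat W_q(e))=\det\bigl(\partial_y^{[\alpha]}\varphi(e_j)\bigr)\,(g_1\cdots g_n)^{-c_q}\,\varphi\bigl(J(g)^{c_q}b^{c_q/l}\bigr).
\]
The operator $\partial_y^{[\alpha]}$ decreases $v_\delta$ by at most $\delta|\alpha|$, and $\sum_\alpha|\alpha|=nc_q$. Hence
\begin{equation}\label{eq:bracket}
 \chi(\widehat W_q(f))\ge\sum\chi(f_j)-(1+n\delta)c_q.
\end{equation}

\emph{Boundedness of $\chi$.} Let $\tilde f$ lift a nonzero $f$. Its norm $\tilde F\in O[x]$ is a multiple of $\tilde f$ and reduces to the norm $F$ of $f$. Let $d$ be the order of $F$ at the origin. Some $\partial_x^{[\alpha]}\tilde F$ with $|\alpha|=d$ has a unit as constant term, so its value at the point $x\in K^n$ is a unit of $O$. This value is the coefficient of $\xi^\alpha$ in the series obtained from $\varphi(\tilde F)$ by the substitution
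\[
 y_i=\sum_{\beta\ne0}g_i^{-1}\partial_x^{[\beta]}(g_i)\,\xi^\beta.
\]
By \eqref{eq:hasse} that coefficient has value at least $\tilde v(\tilde F)-Cd$. Thus $\chi(f)\le Cd$. Now change $f$ by an element of a high power of $\fm$, so that it does not vanish at the other points above the origin. Then $d$ is a fixed linear combination of the values of $f$ under finitely many divisorial valuations centred at $\fm$. Izumi's theorem gives $\chi\le C'\ord_\fm$.

\emph{The contradiction.} For homogeneous $f$ let $\chi'(f)$ be the supremum of $\chi$ over the elements whose term of lowest degree is $f$. Extend $\chi'$ by taking the minimum over homogeneous components. This is a graded filtration with $\chi'\le C'\ord_\fm$. It satisfies \eqref{eq:bracket} because $\widehat W_q$ is homogeneous. It satisfies \eqref{eq:better} because taking lowest terms preserves the codimension of an $\fm$-primary ideal. Proposition~\ref{pr:exposed}(i), followed by passage to the hull, gives a candidate $w\ge\chi'$ with $A(w)\le1+n\delta$. By maximality,
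\[
 \Sigma(v)+\delta G_N/2\le\Sigma(w)\le(1+n\delta)\Sigma(v).
\]
This contradicts \eqref{eq:N}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:deg}]
Take a maximizer $v$ with $A(v)=1$ and an adapted system $(f_i,I)$. Let $u$ be a divisorial valuation of $L_v$ with all $u(\bar f_i)\ge0$, and suppose $\bar A(u)\le0$. The field $L_v$ is the fraction field of $(\gr_vK_0)[\bar t^{\pm1}]$, which is graded by a lattice. The hull of $u$ for this grading is nontrivial, so we may assume that $u$ is invariant. Then $\nu(f)=(v(f),u(\bar f))$ is an invariant Abhyankar valuation with values in lexicographic $\R^2$, and $L_\nu=L_u$. After a linear change among the $f_i$ of equal degree and value, their $\nu$-initial forms are linearly independent.

Apply Lemma~\ref{lem:perturb} with $\psi(a,a')=a+\delta a'$ for small $\delta>0$. Include in the finite set the $f_i$, homogeneous generators of $I$ and $\fm$, the element $b$, a homogeneous logarithmic basis $g$ for $\nu$, and $h_g$. We obtain a candidate $v'$ for which $(f_i,I)$ is adapted. Since $g$ is also a logarithmic basis for $v$, and $\bar g$ is one for $u$,
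\[
 A(v')=1+\delta\bar A(u)\le1,\qquad v'(f_i)=v(f_i)+\delta u(\bar f_i)\ge v(f_i).
\]
So $v'$ is a maximizer and $\Sigma(v')=\Sigma(v)$. Hence $u(\bar f_i)=0$ on every set of indices that is extremal for $v'$. The corresponding $v'$-initial forms lie in the residue field of $u$, which has transcendence degree $n-1$. This contradicts Proposition~\ref{pr:abh}.

The property just proved depends only on $L_v$, $\bar\omega$, $\bar b$ and the $\bar f_i$. By Lemma~\ref{lem:perturb}, a nearby invariant divisorial valuation centred at $\fm$ has the same data. Rescale it to have integer values.
\end{proof}

\section{Graded algebras over a threefold}\label{s:graded}
Let $p>P$. Let $\kappa$ be a function field of dimension three and $M$ a lattice. Let $\Omega=\tau^{m_0}\omega_\kappa\wedge\dlog\tau$ be a homogeneous top form on $\kappa(M)$, where $\dlog\tau$ is the invariant form of the torus. We use $\Omega$ to define $J$, $W_q$ and $\Phi$. An invariant valuation is a pair $w=(u,\xi)$ with $w(f\tau^m)=u(f)+\langle\xi,m\rangle$. For Abhyankar $u$ we have $A_\Omega(w)=A_{\omega_\kappa}(u)+\langle\xi,m_0\rangle$.

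Let $G\subset\kappa[M]$ be a graded $k$-subalgebra with fraction field $\kappa(M)$. Assume:
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item $G$ lies in a finitely generated subalgebra of $\kappa[M]$, each $G_m$ has finite dimension, and some nonzero linear form $\xi_0$ is nonnegative on the weights of $G$.
\item $G$ is closed under all $W_q$ and under $\Phi$.
\item There are finitely many homogeneous elements of $G$ such that $A_\Omega(w)>0$ for every invariant divisorial $w$ that is nonnegative on them.
\end{enumerate}

\subsection{Saturation and the conductor}
Choose homogeneous elements $f_j\tau^{m_j}\in G$ that include those of (G3) and generate a subalgebra $G'$ with fraction field $\kappa(M)$. By (G1) there is a homogeneous $c\in G'$, after enlarging $G'$, with the following properties. The form $\xi_0$ is positive on the weight of $c$. We have $G[1/c]=G'[1/c]=\cO(U)[M]$ for a smooth affine threefold $U$. The $f_j$ are units on $U$, and $\omega_\kappa$ is a generator there. Let $W$ be a smooth projective compactification of $U$ with simple normal crossings (SNC) boundary $\partial W$.

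For a valuation $u$ of $\kappa$, let $u'$ be the monomial valuation of $(W,\partial W)$ with the same values on the boundary components. The two agree on the units of $U$. Local coordinates at the centre of $u$ give
\begin{equation}\label{eq:retract}
 A_\Omega(u,\xi)\ge A_\Omega(u',\xi).
\end{equation}
For divisorial $u$ the difference is $A_{W,\partial W}(u)$, which vanishes only if $u=u'$. The pairs $(u',\xi)$ that are nonnegative on $G'$ form a finite union of rational polyhedral cones. On each of them $A_\Omega$ is linear, and by (G3) it is positive away from the origin.

Let $\cW$ be the set of invariant valuations $w=\ord_E$ with $w\ge0$ on $G$, $w(c)>0$ and $A_\Omega(w)=1$. For such $w$ the right side of \eqref{eq:retract} is a positive integer. So $u=u'$, and $w$ is a lattice point in a bounded part of these cones. Thus $\cW$ is finite. Define
\[
 \bar G=\{Q\in G[1/c]: w(Q)\ge0\text{ for all }w\in\cW\}.
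\]
This is a normal graded domain containing $G$.

\begin{lemma}\label{lem:conductor}
Let $x$ be a separating transcendence basis of $\kappa(M)$ made of homogeneous elements of $G$. Then $J(x)\bar G\subset G$. In particular $\bar G_0=k$.
\end{lemma}
\begin{proof}
Every nonzero $f\in G$ divides, in $G$, a nonzero polynomial in $x$. Let $d(f)$ be the least degree of such a polynomial. Let $\chi(f)$ be the largest $m$ with $f\in c^mG$. This filtration is bounded by a multiple of the valuation defined by $\xi_0$. By (G2) and Lemma~\ref{lem:wronski}(i), it satisfies the hypothesis of Proposition~\ref{pr:exposed}(ii).

Let $Q\in\bar G$ be homogeneous, with $h=c^sQ\in G$. Take a rational $\eta>0$ with $\eta+2\eta d(c)<1$. Proposition~\ref{pr:exposed} gives $w$ and $F$ satisfying \eqref{eq:peak}, with $w\ge0$ on $G$ and $w(c)=1$. Replace $w$ by its hull. Its valuation ring is still closed under $J$, since the differential of any of its elements is a combination, with coefficients in the ring, of differentials of homogeneous elements of the ring. By \eqref{eq:retract}, $A_\Omega(w)>0$. Lemma~\ref{lem:discrete} shows that $w$ is a multiple of a member of $\cW$. Hence $w(h)\ge s$, and $\bar\chi(Fc^{2\eta}h)>s$. For some divisible $m$ we get $(Fc^{2\eta})^mQ^m\in G$.

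Raise this to the power $\floor{q/m}$, and clear the denominators of $J(x)$ and of the remaining power of $Q$. For large $q=p^e$ we obtain a nonzero polynomial $H$ in $x$ with
\[
 \deg H\le q(\eta+2\eta d(c))+O(1)<q,\qquad HJ(x)Q^q\in G.
\]
Let $x^\beta$ be a monomial of $H$ and put $\alpha_i=q-1-\beta_i$. Then $C^e(x^\alpha H\,dx)$ is a nonzero constant times $dx$. So $\Phi^e(x^\alpha HJ(x)Q^q)$ is a nonzero constant times $J(x)Q$, and it lies in $G$ by (G2). Finally $\bar G_0$ is a finite-dimensional domain by (G1).
\end{proof}

\subsection{The threefold of Fano type}
Blow up $W$ outside $U$ so that each $w\in\cW$ has the form $(e_w\ord_D,\xi_w)$ for a boundary component $D$ and an integer $e_w>0$, or the form $(0,\xi_w)$. Let $\sigma\subset M_\R$ be the cone on which the $\xi_w$ of the second kind are nonnegative. Call a prime divisor of $W$ \emph{active} if it meets $U$ or lies under a member of $\cW$. Summing over the active boundary components, put
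\[
 \cD(m)=\sum_D\min_{w\text{ over }D}\frac{\langle\xi_w,m\rangle}{e_w}\,D,\qquad
 B_0=\sum_D\max_{w\text{ over }D}\Bigl(1-\frac1{e_w}\Bigr)D.
\]
This is a polyhedral divisor in the sense of \cite{AH}. For $m\in M$ both $\{\cD(m)\}$ and $\{-\cD(m)\}$ are at most $B_0$.

\begin{lemma}\label{lem:fano}
There is a projective $\Q$-factorial model $S$ of $\kappa$ whose prime divisors are exactly the active ones. It has a klt boundary $B\ge B_0$ with $-(K_S+B)$ ample, and so does every projective $\Q$-factorial birational contraction of $S$. Moreover, with $K_S=\divi(\omega_\kappa)$,
\begin{equation}\label{eq:sections}
 \bar G=\bigoplus_{m\in\sigma\cap M}H^0(S,\floor{\cD(m)})\tau^m,\qquad m_0\in\sigma,\qquad\cD(m_0)=-(K_S+B_0).
\end{equation}
\end{lemma}
\begin{proof}
By (G3) with $u=0$, the weight $m_0$ is interior to the cone spanned by the $m_j$. So for divisible $a$ the linear system $V=\tau^{-am_0}G'_{am_0}\subset\kappa$ is birational. It has no base points on $U$.

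Let $D$ be a prime divisor over $W$. Consider the linear program of minimizing $\langle\xi,m_0\rangle$ subject to $\ord_D(f_j)+\langle\xi,m_j\rangle\ge0$. It is feasible, because monomials of weight zero in the generators are constants. By (G3) the minimum exists and exceeds $-A_{\omega_\kappa}(D)$. By duality it is the maximum of $-\sum\lambda_j\ord_D(f_j)$ on the polyhedron $\{\lambda\ge0:\sum\lambda_jm_j=m_0\}$. If $a$ clears the denominators of the vertices, we obtain
\[
 A_{\omega_\kappa}(D)-\ord_D(V)/a>0\qquad\text{for all }D.
\]

Blow up further outside $U$ so that $H=-\sum\ord_D(V)D$ is free. It is big. Put $\Lambda=-K_W-H/a$. This divisor is supported on $\partial W$, and its coefficients are less than one. If $w\in\cW$ lies over $D$, then $w(V\tau^{am_0})\ge0$ gives
\[
 e_w\bigl(A_{\omega_\kappa}(D)-\ord_D(V)/a\bigr)\le A_\Omega(w)=1.
\]
So $\Lambda\ge B_0$ along the active divisors. Raise the coefficients of all inactive divisors strictly, to values in $[0,1)$, and call the result $\Lambda'$. Choose an effective $H'\sim_\Q H/a$ with $(W,\Lambda'+H')$ klt. Then $K_W+\Lambda'+H'\sim_\Q\Lambda'-\Lambda$. This divisor has Iitaka dimension zero, since a function with only inactive poles lies in $\bar G_0=k$. Its MMP ends on a model $S$ where it is semiample, hence zero. So the MMP contracts exactly the inactive divisors.

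On $S$ the pair $(S,\Lambda+H')$ is klt, $K_S+\Lambda+H'\sim_\Q0$, and $H'$ is big. These properties pass to birational contractions. Write $H'\sim_\Q A+E$ with $A$ ample and $E$ effective, and take $B=\Lambda+(1-\epsilon)H'+\epsilon E$ for small $\epsilon$. The first formula in \eqref{eq:sections} is the definition of $\bar G$. The other two follow from $A_\Omega(w)=1$ for $w\in\cW$.
\end{proof}

For a rational polyhedral cone $\sigma'\subset M_\R$ let $\bar G_{\sigma'}$ be the sum of the pieces with weights in $\sigma'$. Call $\sigma'$ \emph{big} if every element of $\kappa$ is a ratio of two elements of $\bar G_{\sigma'}$ of equal weight. The cone $M_\R$ is big.

\begin{proposition}\label{pr:cm}
For every big $\sigma'$ the algebra $\bar G_{\sigma'}$ is finitely generated and Cohen--Macaulay. The conductor $\fc=\{f\in G:f\bar G\subset G\}$ is contained in no prime of $\bar G$ of height at most two.
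\end{proposition}
\begin{proof}
By (T1), the weights of $\bar G_{\sigma'}$ span a rational polyhedral cone. Replace $\sigma'$ by it and $M$ by the lattice points of its linear span. Subdivide $\sigma'$ into rational cones on each of which $\cD$ is linear and one model $S_i$ from (T1) works. On a common log resolution $W'$ let $\mathcal P(m)$ be the pullback of $\cD(m)_{S_i}$. For divisible $m$ it is the free part of $|\cD(m)|$. So $\mathcal P$ is piecewise linear and concave, and its values are semiample with a fixed SNC support. They are big on the relative interior of $\sigma'$. Put
\[
 \widetilde X=\Spec_{W'}\bigoplus_{m\in\sigma'\cap M}\cO(\floor{\mathcal P(m)}).
\]
Its ring of functions is $\bar G_{\sigma'}$. The free systems on the rays of the subdivision make $\widetilde X$ finite over the product of $W'$ with an affine space. Hence $\bar G_{\sigma'}$ is finitely generated, and $\rho:\widetilde X\to\Spec\bar G_{\sigma'}$ is proper and birational.

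The variety $\widetilde X$ is \'etale locally toric, so it is Cohen--Macaulay. Its canonical sheaf is the sum of the $\cO(K_{W'}+\ceil{\mathcal P(m)})$ over the relative interior of $\sigma'$. Put $A=\cD(m)_{S_i}$. By (T2), the graded pieces of $R^j\rho_*\cO_{\widetilde X}$ and $R^j\rho_*\omega_{\widetilde X}$ are
\[
 H^j(S_i,\floor A)\qquad\text{and}\qquad H^j(S_i,K_{S_i}+\ceil A).
\]
For $j>0$ they vanish by (T3), applied with the boundaries $B-\{A\}$ and $\{-A\}$. Grothendieck duality now shows that the dualizing complex of $\bar G_{\sigma'}$ is concentrated in one degree. This is Kempf's criterion.

Each height one prime of $\bar G$ either avoids $c$ or comes from $\cW$. So $\Omega$ generates the canonical module of $\bar G$, and $\Phi$ generates $\operatorname{Hom}(F_*\bar G,\bar G)$. By (G3) and passage to hulls, $\Spec\bar G$ is klt. Its local rings of dimension at most two are therefore strongly $F$-regular. Such a ring has no nonzero proper $\Phi$-stable ideal. The ideal $\fc$ is nonzero by Lemma~\ref{lem:conductor}. It is $\Phi$-stable because $\Phi(f)g=\Phi(fg^p)\in G$ for $f\in\fc$ and $g\in\bar G$.
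\end{proof}

\section{Lifting from the graded algebra}\label{s:lift}

\subsection{The cone over a log Fano contraction}
Let $\pi:(Y,\Delta)\to Z$ and $D_1,\dots,D_r$ be as in Theorem~\ref{th:fg}, with $Z$ affine, and fix a closed point $z\in Z$. These data descend to a countable algebraically closed field, over which the pair is still uniformly klt. The conclusions of Theorems~\ref{th:cm}--\ref{th:van} near $z$ are unaffected by extension of the ground field. So we may assume that $k$ is countable and enlarge it as needed.

Put $K_0=k(Y)$ and $K_Y=\divi(\omega_Y)$. Choose $l$ so that $L=-l(K_Y+\Delta)$ is Cartier. Set
\[
 R=\bigoplus_{m\ge0}H^0(Y,mL)t^m,\qquad\fm=\fm_z+R_{>0},\qquad\omega=\omega_Y\wedge\dlog t,\qquad b=t^{-1}.
\]
The variety $X=\Spec R$ has dimension $n=5$. An invariant divisorial valuation $w=(u,\xi)$ centred on $X$ has $\xi\ge u(L)$, and
\[
 A(w)=A_{Y,\Delta}(u)+\frac{\xi-u(L)}l,\qquad w(ft^m)=u(\divi(f)+mL)+m(\xi-u(L)).
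\]
These formulas and passage to hulls give (U). They also give $A(\ord_E)\le1$ for the invariant prime divisors on $X$, so $\divi(b)\ge l\divi(\omega)$. Take $v$ from Theorem~\ref{th:deg}. Since $\dim Z>0$, its restriction to $K_0$ is divisorial. Let $\kappa$ be the residue field of this restriction. It has dimension three.

Put $D_0'=-\divi_X(\omega)$. For $i>0$ let $D_i'$ be the closure of the pullback of $D_i$ to the $\mathbb G_m$-torsor $X\setminus V(R_{>0})$ over $Y$. Define
\[
 \cR=\bigoplus_{d\in\Z^{r+1}}\cR_d,\qquad\cR_d=H^0\Bigl(X,\sum d_iD_i'\Bigr)s^d,\qquad G=\gr_v\cR,
\]
where $v(s_i)=0$. Then $G\subset\kappa[M]$, where $M$ records the value of $v$ on $K_0$ and the degrees in $t$ and $s$. Let $\Omega$ be the initial form of $s_0\,\omega\wedge\dlog s$.

\begin{lemma}
The algebra $G$ satisfies \textup{(G1)--(G3)}.
\end{lemma}
\begin{proof}
The coefficients $f\in K_0$ of the homogeneous elements of $\cR$ are regular on a fixed open subset of $Y$. On a small smooth affine chart of the divisor $E$ of $v|_{K_0}$ they have poles only along $E$. So $G$ lies in the ring of Laurent polynomials over the functions on an affine open subset of $E$. Each $G_m$ has finite dimension because $\cR_d$ is a finite $R$-module and $v$ is centred at $\fm$. The function $d\mapsto v(\cR_d)$ is finite and subadditive. By the Hahn--Banach theorem it has a linear minorant $\ell$, and we take $\xi_0=v-\ell$. This proves (G1).

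The ring $\cR$ consists of the functions on a torus torsor over $X_{\rm reg}$. The form $s_0\,\omega\wedge\dlog s$ generates the canonical sheaf of this smooth variety. So $\cR$ is closed under $W_q$ and $\Phi$, and Lemma~\ref{lem:wronski}(iv) gives (G2).

For (G3) take the $\bar f_i$ of Theorem~\ref{th:deg}, the element $\bar bs_0^l$, and a nonzero homogeneous element in each $s$-degree $\pm e_i$. Let $w$ be an invariant divisorial valuation that is nonnegative on them, and let $u$ be its restriction to the fraction field of $\gr_vR$. If $u$ were trivial, $w$ would be too. Hence
\[
 A_\Omega(w)=A_{\bar\omega}(u)+w(s_0)\ge\bar A(u)>0.\qedhere
\]
\end{proof}

\begin{proposition}\label{pr:equal}
We have $G=\bar G$.
\end{proposition}
\begin{proof}
\emph{Formal lifts.} Lift homogeneous generators $\bar h_i$ of $\fc$ to homogeneous $h_i\in\cR$. Then $\gr_v(\cR_{h_i})=\bar G_{\bar h_i}$, and similarly for products of the $h_i$. By Proposition~\ref{pr:cm}, $\fc$ has depth at least three. So the \v Cech complex of the $\bar G_{\bar h_i}$ has $H^0=\bar G$ and $H^1=0$.

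Let $\widehat K$ be the $v$-adic completion of $K$. Let $\widetilde\cR_d\subset\widehat Ks^d$ be the intersection over $i$ of the closures of $(\cR_{h_i})_d$. These groups form a graded ring whose initial forms lie in $\bar G$. Conversely, lift a homogeneous element of $\bar G$ to elements $y_i\in(\cR_{h_i})_d$. If all differences $y_i-y_j$ have value at least $\gamma$, their parts of value $\gamma$ form a cocycle. Correcting the $y_i$ by terms of value $\gamma$ raises this bound to $\gamma+1$. The process converges to an element of $\widetilde\cR_d$. Hence $\gr_v\widetilde\cR=\bar G$.

\emph{Degree zero.} Put $\widetilde R=\widetilde\cR_0$ and $\mathfrak a_\lambda=\{v\ge\lambda\}\subset\widetilde R$. The algebra $\gr_v\widetilde R$ is the part of $\bar G$ of $s$-degree zero. It is finitely generated of dimension $n$. A nonzero homogeneous $c_0\in\fc$ of $s$-degree zero multiplies it into $\gr_vR$. So it is nonnegatively graded by $v$, with $k$ in degree zero. Thus $\widetilde R$ is a complete Noetherian local domain of dimension $n$, and $\mathfrak a_{C\lambda}\subset\widetilde\fm^\lambda$ for some $C$. Comparing with the quotient by $c_0$ gives
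\begin{equation}\label{eq:deficit}
 \dim_k\widetilde R/(R+\mathfrak a_\lambda)=O(\lambda^{n-1}).
\end{equation}

We claim that $\fm\widetilde R$ is $\widetilde\fm$-primary. Otherwise it lies in a prime $\mathfrak p$ with $\dim\widetilde R/\mathfrak p=1$. Take $y\in\widetilde\fm\setminus\mathfrak p$ and consider the length of $\widetilde R/(\mathfrak p^a,y^{ja})$. It is at least the multiplicity of $y^{ja}$ on $\widetilde R/\mathfrak p^a$, hence at least $c_1ja^n$ for a fixed $c_1>0$. On the other hand, $(\mathfrak p^a,y^{ja})$ contains $\fm^a$ and $\mathfrak a_{C'ja}$. By \eqref{eq:deficit} the length is $O(a^n)+O((ja)^{n-1})$. This is impossible for large $j$ and $a\to\infty$.

So $\widetilde R$ is finite over the completion $\widehat R$ of $R$ at $\fm$. The ring $\widehat R$ is a normal domain of dimension $n$, so it injects into $\widetilde R$. By \eqref{eq:deficit} the quotient module has dimension less than $n$. Hence the extension is birational, and $\widetilde R=\widehat R$.

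\emph{All degrees.} We have $\widetilde\cR_d\cdot\cR_{-d}\subset\widehat R$. The modules $\cR_d$ and $\cR_{-d}$ are dual to each other, and completion is flat. Therefore $\widetilde\cR_d\subset\cR_d\widehat R$. Since $\cR_d$ is dense in the latter module, all the initial forms lie in $G$.
\end{proof}

\subsection{Finite generation, depth and vanishing}
\begin{proof}[Proof of Theorem~\ref{th:fg}]
By Propositions~\ref{pr:cm} and~\ref{pr:equal}, $G$ is finitely generated. Let $\cR'\subset\cR$ be generated over $R$ by homogeneous lifts of generators of $G$ and by the modules $\cR_{\pm e_i}$. Then $\cR'_d$ is $v$-adically dense in $\cR_d$. By Izumi's theorem and the Artin--Rees lemma, $\cR_d=\cR'_d+\fm\cR_d$. The graded Nakayama lemma shows that $\cR'$ and $\cR$ agree after localizing at $z$.

Over $X_{\rm reg}$, the variety $\Spec\cR'$ is the torsor whose functions form $\cR$. Consider the union of its non-normal locus and its prime divisors over $X_{\rm sing}$. This closed set is invariant under the grading torus, so its image in the quotient $Z$ is closed. The image does not contain $z$. On its complement $\cR'=\cR$. The algebra in the theorem is the part of $\cR$ of degree zero in $t$ and $s_0$, so it is finitely generated near $z$. For a flipping contraction, take for $D_1$ a Cartier multiple of $K_Y+\Delta$.
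\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:cm} and~\ref{th:van}]
Let $D=D_1$ be $\pi$-ample and put $R_D=\bigoplus_{m\ge0}H^0(Y,mD)s_1^m$. By Proposition~\ref{pr:equal}, $\gr_vR_D=\bar G_{\sigma'}$, where $\sigma'$ is the big cone on which the degrees in $t$ and $s_0$ vanish and the degree in $s_1$ is nonnegative. This ring is Cohen--Macaulay of dimension five by Proposition~\ref{pr:cm}. Give $s_1$ a large integral weight. The graded ring is unchanged, and the valuation becomes centred at the maximal ideal $\mathfrak M=\fm_z+(R_D)_{>0}$. It defines the $\mathfrak M$-adic topology by Izumi's theorem. So a homogeneous regular sequence in the graded ring lifts to a regular sequence in $(R_D)_{\mathfrak M}$. Thus $R_D$ is Cohen--Macaulay at $\mathfrak M$.

For Theorem~\ref{th:cm} take $Z=Y$, and shrink $Y$ so that $eD$ is principal for some $e>1$. As a module over a polynomial ring $\cO(Y)[T]$, the ring $R_D$ is the direct sum of the $H^0(Y,iD)[T]$ for $0\le i<e$. Each summand has depth five at $(\fm_z,T)$. Hence each $\cO_Y(iD)$ has depth four at $z$.

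For Theorem~\ref{th:van}, we first note that the canonical module of $R_D$ lives in positive degrees. If $\pi$ is birational, $(R_D)_{>0}$ is a prime of height one, along which $fs_1^j\omega_Y\wedge\dlog s_1$ has order $j-1$. Otherwise a section of degree $j$ is a section of $K_Y+jD$. For $j\le0$ this divisor has negative degree on the generic fibre. Graded local duality and the Cohen--Macaulay property now give $R\Gamma_{\mathfrak M}(R_D)_m=0$ for $m\ge0$. This complex is $R\Gamma_{\fm_z}$ of the complex $R\Gamma_{(R_D)_{>0}}(R_D)_m$, which has finitely generated cohomology over $\cO(Z)$. The latter complex therefore vanishes at $z$. Its cohomology in degree $i+1$ is $H^i(Y,mD)$ for $i>0$. Take $m=0$ and $m=1$.
\end{proof}

\subsection{Complements}
\begin{proof}[Proof of Theorem~\ref{th:comp}]
Take $N_0$ and $P_0$ from (T4), and make the preceding construction with $\Delta=0$ and $r=0$. Its countable field embeds in the uncountable ground field, over the original field of definition. Divisors over the larger field specialize to the smaller one with the same log discrepancy. So it suffices to work over the countable field.

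The pair $(S,B_0)$ of Lemma~\ref{lem:fano} has standard coefficients, and $-(K_S+B_0)$ is big. Apply (T4) on the model from (T1) where this divisor is semiample, and take the crepant transform on $S$. By \eqref{eq:sections} we obtain $\varsigma\tau^{N_0m_0}\in\bar G$ with $N_0A_{\omega_\kappa}(u)\ge u(\varsigma)$ for all divisorial valuations $u$ of $\kappa$. The weight $m_0$ has degree zero in $t$ and degree one in $s_0$. By Proposition~\ref{pr:equal}, our element is the initial form of $fs_0^{N_0}$ for some $f\in H^0(Y,-N_0K_Y)$. Put $B=\divi(f)/N_0-K_Y\ge0$.

The pluriform $\bar\omega^{N_0}/\bar f$ is the product of $\omega_\kappa^{N_0}/\varsigma$ with a power of the invariant form of a torus. It has weight zero, so $v|_{K_0}$ has log discrepancy zero for $(Y,B)$. By Lemma~\ref{lem:dense} and passage to hulls, every valuation $u$ of $L_v$ satisfies $N_0A_{\bar\omega}(u)\ge u(\bar f)$. In terms of $h=f^lt^{N_0}\in R$ this reads
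\[
 u(\bar h)\le lN_0\bar A(u).
\]

Let $E$ be a divisor over $Y$ with centre in $\pi^{-1}(z)$. Extend $\ord_E$ to an invariant divisorial valuation $w$ centred at $\fm$. Define a graded filtration $\chi$ on $\gr_vR$ by taking the supremum of $w$ over the elements with a given initial form. It is bounded by Izumi's theorem. By Lemma~\ref{lem:wronski}(iii) and~(iv), it satisfies the hypothesis of Proposition~\ref{pr:exposed}(i) with $a=A(w)$. We obtain a valuation $u\ge\chi$ with $\bar A(u)\le A(w)$. Hence
\[
 w(h)\le u(\bar h)\le lN_0\bar A(u)\le lN_0A(w).
\]
This says that $A_{Y,B}(E)\ge0$.
\end{proof}

\end{document}
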